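\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\T{\mathbb T}\def\V{\mathbb V}
\def\bP{\mathbf P}\def\bE{\mathbf E}\def\be{\mathbf e}\def\bl{\mathbf l}\def\bz{\mathbf z}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cK{\mathcal K}\def\cC{\mathcal C}
\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cZ{\mathcal Z}\def\cB{\mathcal B}
\def\fd{\mathfrak d}\def\eps{\varepsilon}\def\one{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Toral translations and curved sets.]{An error term in the equidistribution of toral translations for curved sets.}
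\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the visits of an orbit of a random translation of the $d$-dimensional torus, $d\ge2$, to a fixed subset. For every convex body, every semialgebraic set and every initial point we show that the error term at time $N$, divided by $N^{(d-1)/2d}$, has a limit distribution. The limit is non-trivial unless the Gaussian curvature of the boundary vanishes almost everywhere. This answers a question of Dolgopyat and Fayad about convex bodies, and it answers their question about semialgebraic sets whenever the boundary has a curved piece.
\end{abstract}

\maketitle

\section{Introduction.}

Let $\Omega\subset\R^d$ be a bounded Borel set. For $\alpha,x\in\T^d=\R^d/\Z^d$ put
$$D_N(\Omega,\alpha,x)=\sum_{n=1}^N\sum_{l\in\Z^d}\one_\Omega(x+n\alpha+l)-N\,\mathrm{Vol}(\Omega).$$
If $\partial\Omega$ has zero volume and $1,\alpha_1,\dots,\alpha_d$ are rationally independent, then $D_N=o(N)$ by Weyl's theorem. The size of $D_N$ depends irregularly on $N$ and $\alpha$, so it is natural to take $\alpha$ random and to look for a limit distribution. Kesten \cite{Ke} proved that for an interval and uniformly distributed $(\alpha,x)$ the ratio $D_N/\ln N$ converges to a Cauchy law. For boxes of random shape in higher dimensions the Cauchy law was obtained in \cite{DF2}. Almost sure bounds for boxes are due to Beck \cite{Be}.

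From now on $d\ge2$. Curved sets were studied by Dolgopyat and Fayad \cite{DF1}. They proved that if $\Omega$ is a convex body with analytic boundary of positive curvature, and $(r,\alpha,x)$ is uniformly distributed on $[r_1,r_2]\times\T^d\times\T^d$, then
\begin{equation}\label{DFthm}
\frac{D_N(r\Omega,\alpha,x)}{r^{(d-1)/2}N^{(d-1)/2d}}\quad\text{converges in law.}
\end{equation}
Their survey \cite[Section 3.2]{DF3} poses the following two problems.

\smallskip
(Q1) Does \eqref{DFthm} remain valid when the lattice is fixed, so that there is no random dilation? Does it remain valid when $x$ is fixed?

(Q2) Let $\Omega$ be semialgebraic, and let the torus $\R^d/A\Z^d$, the translation and the initial point be random, with a smooth joint density. Is there a sequence $a_N$ such that $D_N/a_N$ converges in law?
\smallskip

Question (Q1) is asked there for boxes as well, but we are concerned with convex bodies. We show that $r$ and $x$ can both be fixed, and that neither analyticity nor convexity is needed. We know of no earlier limit theorem of this kind for a fixed curved set.

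We work with the following class of sets. Let $\Omega$ have finite perimeter, and denote by $\Sigma$, $\nu$ and $\sigma$ its reduced boundary, outer unit normal and surface measure. For a convex body, $\Sigma$ is $\partial\Omega$ up to a null set. Assume that

\smallskip
(A1) $\sigma(B)\le Cr^{d-1}$ for every ball $B$ of radius $r$;

(A2) $\sigma$-almost all of $\Sigma$ is covered by countably many $C^2$ hypersurfaces.
\smallskip

\noindent By (A2), the Gaussian curvature $\cK(y)$ is defined for almost every $y\in\Sigma$. For $\xi\in\R^d\setminus\{0\}$ let $\Sigma(\xi)$ be the set of $y$ such that $\cK(y)\ne0$ and $\nu(y)=\pm\xi/|\xi|$. Assume also that

\smallskip
(A3) $\mathrm{Card}\,\Sigma(\xi)\le C$ for almost every $\xi$.
\smallskip

\noindent We call such sets \emph{admissible}. We say that $\Omega$ is \emph{curved} if $\sigma(\cK\ne0)>0$.

Every convex body is admissible. Indeed, a convex function coincides with a $C^2$ function outside a set of arbitrarily small measure \cite{Al}, and almost every support hyperplane touches the body at one point. Every bounded semialgebraic set is admissible too. Its boundary is a finite union of analytic manifolds, and (A1), (A3) follow from Crofton's formula and the uniform bound on the number of components in a semialgebraic family.

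\begin{theorem}\label{ThMain}
Let $\Omega$ be admissible, fix $x\in\R^d$, and let $\alpha$ have an absolutely continuous distribution $\bP$ on $\T^d$.

$(a)$ The ratio $D_N(\Omega,\alpha,x)/N^{(d-1)/2d}$ converges in law to the random variable $\cX(\Omega-x)$ defined by \eqref{DefX} below. The limit does not depend on $\bP$.

$(b)$ If $\Omega$ is not curved, the limit is zero. If $\Omega$ is curved and, for almost every $\xi$, the points of $\Sigma(\xi)$ are distinct modulo $\Z^d$, then the limit is not constant.
\end{theorem}

The last condition holds whenever the closure of $\Omega$ projects injectively to $\T^d$. Theorem \ref{ThMain} answers (Q1). The next result shows that fixing the parameters usually does not even change the limit.

\begin{theorem}\label{ThAnalytic}
Let $\Omega$ be a convex body with analytic boundary of positive curvature. Fix $r>0$ and $x\in\R^d$, and suppose that $r\Omega-x$ is not centrally symmetric about a point of $\Q^d$. If $\alpha$ has an absolutely continuous distribution, then the ratio in \eqref{DFthm} has the same limit as for random $(r,\alpha,x)$.
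\end{theorem}

The excluded case contains, for example, a ball centered at the initial point. It is still covered by Theorem \ref{ThMain}.

We turn to (Q2). In the coordinates given by $A$, the error term for the torus $\R^d/A\Z^d$ is $D_N(A^{-1}\Omega,\alpha,x)$.

\begin{theorem}\label{ThSemi}
Let $\Omega$ be a bounded curved semialgebraic set, and let $(A,\alpha,x)$ have an absolutely continuous distribution on $GL_d(\R)\times\T^d\times\T^d$. Then $D_N(A^{-1}\Omega,\alpha,x)/N^{(d-1)/2d}$ converges in law to a non-constant random variable.
\end{theorem}

This applies to all bounded semialgebraic domains with $C^2$ boundary, since the curvature is non-zero at the point farthest from the origin. In the plane it applies to every bounded semialgebraic set that is not, up to a null set, a finite union of polygons. We do not settle (Q2) for sets that are not curved, such as polytopes, cylinders and cones. For them we only show that $D_N=o(N^{(d-1)/2d})$ in probability.

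We now define $\cX$. Write $e(t)=e^{2\pi it}$.

\subsection*{The amplitudes}
For $y\in\Sigma(\xi)$ let $s(y,\xi)$ be the signature of the Hessian at $y$ of the function $y'\mapsto\xi\cdot y'$ on the boundary. Put
\begin{equation}\label{Defa}
a(y,\xi)=\frac{i}{2\pi}\,\frac{\xi\cdot\nu(y)}{|\xi|}\,\frac{e(-s(y,\xi)/8)}{\sqrt{|\cK(y)|}} .
\end{equation}

\subsection*{The random character}
Let $\V$ be the space of real $(d+1)\times d$ matrices, with scalar product $\langle K,\theta\rangle=\sum K_{ab}\theta_{ab}$. For a row vector $m\in\R^{d+1}$ and $y\in\R^d$ put $m\otimes y=(m_ay_b)\in\V$, so that $\langle K,m\otimes y\rangle=(mK)\cdot y$.

Set $\kappa(\theta)=0$ if $\theta\in\V$ has an irrational entry. If $q\theta$ is an integer matrix, let $\kappa(\theta)$ be the average of $e(\langle K,\theta\rangle)$ over the matrices $K$ modulo $q$ that have rank $d$ modulo each prime factor of $q$. This does not depend on the choice of $q$. The function $\kappa$ is positive definite (see \eqref{KappaP}). By Bochner's theorem there is a random homomorphism $\chi$ from the discrete group $\V$ to the unit circle with
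$$\bE_\chi\,\chi(\theta)=\kappa(\theta).$$
In particular, if no non-trivial integer combination of $\theta_1,\theta_2,\dots$ is rational, then $\chi(\theta_1),\chi(\theta_2),\dots$ are independent and uniformly distributed.

\subsection*{The limit variable}
Let $\Gamma=SL_{d+1}(\Z)$, and let $\mu$ be the Haar measure on $SL_{d+1}(\R)$ for which $\Gamma$ has covolume one. The rows of $E\in SL_{d+1}(\R)$ generate a lattice. We write its points as $mE=(\xi_m,z_m)\in\R^d\times\R$, where $m\in\Z^{d+1}$, and we set
\begin{equation}\label{DefX}
\cX(\Omega)=\sum_{m\in\Z^{d+1}\setminus\{0\}}\frac{e(z_m)-1}{2\pi i z_m}\;\frac{1}{|\xi_m|^{(d+1)/2}}\sum_{y\in\Sigma(\xi_m)}a(y,\xi_m)\,\overline{\chi(m\otimes y)} .
\end{equation}

\begin{lemma}\label{LmSeries}
For almost every $E$ the series \eqref{DefX} converges unconditionally in $L^2$ with respect to $\chi$. The distribution of its sum depends only on the coset $\Gamma E$.
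\end{lemma}

The sum is real, since the terms $m$ and $-m$ are conjugate. We make it a random variable by choosing $E$ according to $\mu$ in a fundamental domain of $\Gamma$, and then choosing $\chi$. There is no problem of measurability: for each $E$ only countably many values of $\chi$ are used, and the Fourier coefficients of their joint law are Borel functions of $E$.

The proof follows the scheme by which Dolgopyat and Fernando \cite{DFe} found the error of the Edgeworth expansion for discrete random variables, and which goes back to \cite{DF1}. After a Fourier expansion only the resonant frequencies matter. Here these are the $k$ of size $N^{1/d}$ for which $k\cdot\alpha$ is within $O(1/N)$ of an integer. They are the short vectors of a lattice that equidistributes, and each of them carries a rapidly oscillating phase.

In both of those papers the phases are handled by integrating over auxiliary continuous parameters: the position of an atom in \cite{DFe}, and $r$ and $x$ in \cite{DF1}. We have no such parameter. We use instead the integer matrix $K$ formed by the frequencies of a basis of the lattice. The integral over $\alpha$ unfolds into a sum over $K$, and Euler's identity turns each phase into a locally linear function of $K$ with no constant term. This produces the character $\chi$. It also removes the need to know that the phases are independent, which is where \cite{DF1} uses analyticity.

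For linear phases, equidistribution results of this type are due to Marklof and Str\"ombergsson \cite{MS}. Counting primitive matrices is a familiar route to equidistribution of lattices, see \cite{Sch}. Kloosterman sums were used to study completions of primitive vectors in \cite{DS}, and to study affine lattices in \cite{St}.

The paper is arranged as follows. In Section \ref{ScCut} we discard the non-resonant frequencies. Section \ref{ScFour} gives a stationary phase formula, valid on average, for admissible sets. The joint equidistribution of the lattice and the phases is proved in Section \ref{ScLat}, and Theorem \ref{ThMain}(a) is deduced in Section \ref{ScRes}. Theorems \ref{ThAnalytic} and \ref{ThSemi} are proved in Section \ref{ScApp}. Lemma \ref{LmSeries} and Theorem \ref{ThMain}(b) are left to Section \ref{ScSeries}.

Constants denoted by $C$ and $c$ may depend on $\Omega$ and on the data fixed in a given statement, but never on $N$. Norms $\|\cdot\|_p$ of functions on a torus refer to Lebesgue measure.

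\section{Truncation.}\label{ScCut}

Replacing $\Omega$ by $\Omega-x$, we assume that $x=0$. Put
$$\rho=N^{1/d},\qquad \Delta_N=\rho^{-(d-1)/2}D_N,\qquad c_k=\int_\Omega e(-k\cdot y)\,dy,\qquad b_k=|k|^{(d+1)/2}c_k .$$
The map $\alpha\mapsto n\alpha$ preserves Lebesgue measure. Hence, in $L^2(\T^d)$,
$$D_N=\sum_{k\ne0}c_k\,G_N(k\cdot\alpha),\qquad G_N(\theta)=\sum_{n=1}^Ne(n\theta).$$
By the Gauss--Green formula,
\begin{equation}\label{Green}
b_k=\frac{i}{2\pi}|k|^{(d-1)/2}\int_\Sigma\frac{k\cdot\nu(y)}{|k|}\,e(-k\cdot y)\,d\sigma(y).
\end{equation}
We measure sequences indexed by $\Z^d\setminus\{0\}$ by the seminorm
$$\|b\|_*=\limsup_{R\to\infty}R^{-d}\sum_{0<|k|\le R}|b_k| .$$
The first lemma is a discrete form of an estimate of Agmon and H\"ormander \cite{AH}.

\begin{lemma}\label{LmShell}
For $g\in L^2(\sigma)$ and $R\ge1$,
$$\sum_{|k|\le R}\Big|\int g(y)e(-k\cdot y)\,d\sigma(y)\Big|^2\le CR\,\|g\|^2_{L^2(\sigma)} .$$
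In particular, $\sum_{R\le|k|<2R}|c_k|^2\le C/R$ and $\|b\|_*<\infty$.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be a Schwartz function with $\varphi\ge1$ on the unit ball. By Poisson summation the left side is at most
$$\iint g(y)\overline{g(y')}\sum_{l\in\Z^d}R^d\widehat\varphi\big(R(y-y'+l)\big)\,d\sigma(y)\,d\sigma(y').$$
By (A1), the projection of $\sigma$ to $\T^d$ gives mass $O(r^{d-1})$ to every ball of radius $r$. So the absolute value of the kernel has integral $O(R)$ in each variable, and Schur's test applies. The last two claims follow from \eqref{Green}.
\end{proof}

For a function $F$ on $\R^d\times\R$ and a sequence $b'$ let
$$Y_N(F,b')=\sum_{k\ne0}\sum_{l\in\Z}F\big(k/\rho,\;N(k\cdot\alpha+l)\big)\,b'_k .$$
Suppose that $F(\xi,z)$ vanishes for $|\xi|>2T$. Since $k\cdot\alpha$ is uniformly distributed modulo one,
\begin{equation}\label{L1}
\limsup_{N\to\infty}\|Y_N(F,b')\|_1\le(2T)^d\,\|b'\|_*\,\sup_\xi\int|F(\xi,z)|\,dz .
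\end{equation}

Given $T,H,H'\ge4$, we choose three cut-off functions with values in $[0,1]$. The function $\psi$ is continuous, equals $1$ on $[1/T,T]$ and vanishes outside $[1/(2T),2T]$. The function $W\in C_c^\infty(0,1)$ equals $1$ on $[1/H,1-1/H]$ and has total variation $2$. The function $\vartheta\in C_c(\R)$ equals $1$ on $[-H',H']$. Put
\begin{equation}\label{DefF}
\check W(z)=\int W(t)e(tz)\,dt,\qquad F(\xi,z)=\frac{\psi(|\xi|)}{|\xi|^{(d+1)/2}}\,\check W(z)\,\vartheta(z).
\end{equation}
The outcome of this section is the following estimate.

\begin{proposition}\label{PrCut}
$$\limsup_{N\to\infty}\|\Delta_N-Y_N(F,b)\|_1\le CT^{-1/4}+C_TH^{-1/8}+C_T\int_{|z|>H'}|\check W(z)|\,dz .$$
\end{proposition}

Since $x$ is fixed, parallel frequencies do not give orthogonal terms. We therefore sort the frequencies by their greatest common divisor as well as by their size. For $R,Q\in\{1,2,4,\dots\}$ let
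$$\cB(R,Q)=\{k:\ R\le|k|<2R,\ Q\le\gcd(k)<2Q\}.$$
This set has at most $CR^dQ^{1-d}$ elements.

\begin{lemma}\label{LmBlock}
Let $M=R/\rho$, $\beta=(3d-4)/8\ge1/4$ and $|t_k|\le1$. For a continuous function $G$ on $\T$ with zero mean put
$$Z(G)=\rho^{-(d-1)/2}\sum_{k\in\cB(R,Q)}t_kc_k\,G(k\cdot\alpha).$$
Then

$(a)$ $\|Z(G_N)\|_2\le CQ^{1/8}M^{-1/2}$;

$(b)$ $\|Z(G)\|_{8/7}\le C(M/Q)^{\beta}\,N^{-1/8}\|G\|_{8/7}$.
\end{lemma}

\begin{proof}
(a) Write $k=jk_0$ with $k_0$ primitive and $Q\le j<2Q$. The frequencies of $G_N(k\cdot\alpha)$ are positive multiples of $k_0$, so terms with different $k_0$ are orthogonal. For $jk_0$ and $j'k_0$ the scalar product is the number of pairs $n,n'\le N$ with $nj=n'j'$, which is at most $N\gcd(j,j')/Q$. (Sums of this kind go back to G\'al \cite{Ga}.) We have
$$\sum_{Q\le j'<2Q}\frac{\gcd(j,j')}{Q}\le\sum_{t\mid j}\frac tQ\cdot\frac{2Q}t\le CQ^{1/4}$$
by the divisor bound. Schur's test and Lemma \ref{LmShell} give $\|Z(G_N)\|_2^2\le C\rho^{1-d}Q^{1/4}N/R$, as required.

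(b) Consider the operator that sends a function $\Theta$ on $\cB(R,Q)\times\T$ to
$$\sum_{k\in\cB(R,Q)}\Big(\Theta(k,k\cdot\alpha)-\int_\T\Theta(k,\theta)\,d\theta\Big).$$
Its norm from $L^1$ to $L^1$ is at most $2$. If $k$ and $k'$ are not parallel, then $k\cdot\alpha$ and $k'\cdot\alpha$ are independent modulo one. Each line through the origin contains at most $2Q$ points of $\cB(R,Q)$. So the norm from $L^2$ to $L^2$ is at most $\sqrt{2Q}$. By the Riesz--Thorin theorem the norm from $L^{8/7}$ to $L^{8/7}$ is $O(Q^{1/8})$.

By H\"older's inequality and Lemma \ref{LmShell}, the $\ell^{8/7}$ norm of $(c_k)$ on $\cB(R,Q)$ is at most $C(R^dQ^{1-d})^{3/8}R^{-1/2}$. Thus
$$\|Z(G)\|_{8/7}\le C\rho^{-(d-1)/2}(R/Q)^\beta\|G\|_{8/7}.$$
It remains to note that $\rho^{\beta-(d-1)/2}=N^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrCut}]
First we insert the factor $\psi(|k|/\rho)$ in the series for $\Delta_N$. Apply Lemma \ref{LmBlock} with $t_k=1-\psi(|k|/\rho)$, noting that $\|G_N\|_{8/7}\le CN^{1/8}$. If $M\le1$, part (b) bounds the sum over $Q$ by $CM^{1/4}$. If $M>1$, we use (a) for $Q\le M^2$ and (b) for $Q>M^2$, and obtain $CM^{-1/4}$. Only the dyadic scales $M<1/T$ and $M>T/2$ occur, so the total error in $L^1$ is $O(T^{-1/4})$.

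Next we replace $G_N(\theta)$ by $\sum_nW(n/N)e(n\theta)$. The difference $G$ has zero mean. For $N\ge H$, summation by parts gives $|G(\theta)|\le C\min(N/H,1/|\theta|)$ on $[-\frac12,\frac12]$. Hence $\|G\|_{8/7}\le C(N/H)^{1/8}$. Summing (b) over all $Q$ and over $M\le2T$ bounds this error by $C_TH^{-1/8}$.

Finally, Poisson summation gives
$$\sum_nW(n/N)e(n\theta)=N\sum_{l\in\Z}\check W(N(\theta+l)).$$
Since $N=\rho^{(d-1)/2}\rho^{(d+1)/2}$, we have arrived at $Y_N(F,b)$ without the factor $\vartheta$. The cost of inserting that factor is bounded by \eqref{L1}.
\end{proof}

\section{Asymptotics of the Fourier coefficients.}\label{ScFour}

By (A2) and the regularity of $\sigma$, almost all of $\Sigma$ is covered by disjoint compact sets $\Sigma_1,\Sigma_2,\dots\subset\Sigma$ with the following properties. After a permutation of the coordinates, $\Sigma_j$ lies in a graph
$$S_j=\{(u,\phi_j(u)):u\in U_j\},$$
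where $\phi_j\in C^2_c(\R^{d-1})$ and $U_j$ is an open ball of diameter less than one. On $\Sigma_j$ the vector $\nu$ agrees with a continuous unit normal of $S_j$, which we also call $\nu$. Moreover, each piece is of one of two kinds.

\smallskip
\emph{Flat:} $\det\nabla^2\phi_j=0$ at all points of $\Sigma_j$.

\emph{Curved:} on $U_j$ the matrix $\nabla^2\phi_j$ is so close to a fixed invertible matrix that
\begin{equation}\label{BiLip}
|\nabla\phi_j(u)-\nabla\phi_j(u')|\ge c|u-u'|,\qquad u,u'\in U_j .
\end{equation}

The Gauss map of a $C^2$ hypersurface sends null sets to null sets. So we may, and will, define $\Sigma(\xi)$ using only the curved pieces.

For a curved piece, let $\cC_j$ be the open cone of non-zero vectors normal to $S_j$. Each $\xi\in\cC_j$ is normal at a unique point $y_j(\xi)$, which is a $C^1$ function of $\xi$. The function $h_j(\xi)=\xi\cdot y_j(\xi)$ is homogeneous of degree one. Since $\xi$ is orthogonal to the tangent plane at $y_j(\xi)$,
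\begin{equation}\label{Gradh}
\nabla h_j=y_j .
\end{equation}
Formula \eqref{Defa} makes sense at all points of $S_j$. Given $J$ and functions $g_j\in C_c(S_j)$, define
\begin{equation}\label{Defb'}
u_j(\xi)=g_j(y_j(\xi))\,a(y_j(\xi),\xi),\qquad b'_k=\sum_{j\le J}u_j(k)\,e(-h_j(k)).
\end{equation}
Here and below, such sums run over the curved pieces only, and $u_j=0$ outside $\cC_j$. The function $u_j$ is continuous on $\R^d\setminus\{0\}$, and its support there is contained in $\cC_j$.

\begin{proposition}\label{PrPhase}
$$\|b-b'\|_*\le C\,\sigma\Big(\Sigma\setminus(\Sigma_1\cup\dots\cup\Sigma_J)\Big)^{1/2}+C_J\sum_{j\le J}\|g_j-\one_{\Sigma_j}\|_{L^2(S_j)} .$$
\end{proposition}

The usual pointwise stationary phase formula needs more than two derivatives, so we prove a version in the mean. Drop the index $j$. For $g\in L^2$ with compact support in $U$, and $k=(k',t)\in\Z^{d-1}\times\Z$, put
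$$\cI_g(k)=\int g(u)\,e(-k'\cdot u-t\phi(u))\,du,\qquad \cJ_g(k)=|k|^{(d-1)/2}\cI_g(k).$$

\begin{lemma}\label{LmStat}
$(a)$ $\|\cJ_g\|_*\le C\|g\|_{L^2}$.

$(b)$ If $g$ vanishes outside a compact set $Z\subset U$ on which $\det\nabla^2\phi=0$, then $\|\cJ_g\|_*=0$.

$(c)$ If \eqref{BiLip} holds and $g\in C_c(U)$, then $\|\cJ_g-\cJ_g^0\|_*=0$. Here
$$\cJ^0_g(k)=\Big(\frac{|k|}{|t|}\Big)^{\frac{d-1}2}\frac{g(u_0)}{|\det\nabla^2\phi(u_0)|^{1/2}}\;e\Big(-\frac{\sgn(t\nabla^2\phi(u_0))}8-k'\cdot u_0-t\phi(u_0)\Big)$$
if $t\neq0$ and $\nabla\phi(u_0)=-k'/t$ for some $u_0\in U$, and $\cJ_g^0(k)=0$ otherwise. The symbol $\sgn$ denotes the signature.
\end{lemma}

\begin{proof}
The ball $U$ lies in a unit cube, so Parseval's identity gives
\begin{equation}\label{Pars}
\sum_{k'}|\cI_g(k',t)|^2=\|g\|_{L^2}^2\qquad\text{for each }t.
\end{equation}
Hence $R^{-d}\sum_{|k|\le R}|\cJ_g(k)|^2\le C\|g\|^2_{L^2}$. This proves (a). It also shows that a set of frequencies of upper density $\eps$ contributes $O(\sqrt\eps)$ to $\|\cJ_g\|_*$.

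(b) Let $\mu_t=\sum_{k'}|\cI_g(k',t)|^2\delta_{k'/t}$. For fixed $v\in\R^{d-1}$ and $|t|\to\infty$, Parseval's identity gives
\begin{align*}
\int e(v\cdot s)\,d\mu_t(s)&=\int g(u+v/t)\,\overline{g(u)}\;e\big(t\phi(u)-t\phi(u+v/t)\big)\,du\\
&\longrightarrow\int|g(u)|^2e(-v\cdot\nabla\phi(u))\,du .
\end{align*}
By L\'evy's continuity theorem, $\mu_t$ converges weakly to a measure carried by the compact set $-\nabla\phi(Z)$. This set is null by Sard's theorem. Cover it by a finite union $V$ of open balls of total volume less than $\eps$. The frequencies with $k'/t\in V$ have upper density $O(\eps)$. The others contribute nothing to $\|\cJ_g\|_*$, because $\mu_t(V^c)\to0$. Now let $\eps\to0$.

(c) By (a) and the bound $|\cJ_g^0|\le C\|g\|_\infty$, we may assume that $g$ is smooth. We may also restrict attention to $|t|\ge\eps|k|$, since the remaining frequencies have upper density $O(\eps)$.

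Let $\delta=|t|^{-1/2}$. Let $\phi_t$ be the mollification of $\phi$ at scale $\delta$ by a smooth compactly supported kernel whose first and second moments vanish. Since $\nabla^2\phi$ is uniformly continuous, we have, uniformly as $|t|\to\infty$,
$$\phi_t-\phi=o(\delta^2),\qquad\nabla\phi_t-\nabla\phi=o(\delta),\qquad\nabla^n\phi_t=O(\delta^{2-n})\quad(n\ge2).$$
By \eqref{Pars}, applied to $g\,(e(t\phi-t\phi_t)-1)$, replacing $\phi$ by $\phi_t$ changes $\cI_g(\cdot,t)$ by $o(1)$ in $\ell^2$. This change is invisible to $\|\cdot\|_*$.

Put $s=-k'/t$. Let $u_0\in U$ solve $\nabla\phi(u_0)=s$ if this is possible, and let $u_0$ be the center of $U$ otherwise. After the substitution $u=u_0+\delta v$ the modified integral becomes
$$\delta^{d-1}e(-k'\cdot u_0-t\phi(u_0))\int g(u_0+\delta v)\;e\Big(-\frac t{|t|}\Theta(v)\Big)\,dv,$$
where $\Theta(v)=\delta^{-2}\big(\phi_t(u_0+\delta v)-\phi(u_0)-\delta s\cdot v\big)$. Each derivative of $\Theta$ of order at least two is bounded uniformly in $k$, and so is each derivative of the amplitude.

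Suppose that $s\notin\nabla\phi(U)$. The set $\nabla\phi(U)$ is open, so $s$ stays at a positive distance from $\nabla\phi(\supp g)$. Thus $|\nabla\Theta|\ge c/\delta$ on the support of the amplitude, and $d$ integrations by parts show that the integral over $v$ is $O(\delta)$.

Suppose that $s=\nabla\phi(u_0)$. By \eqref{BiLip}, $|\nabla\Theta(v)|\ge c|v|-o(1)$ on the support of the amplitude. After a smooth cut-off, $d$ integrations by parts show that the region $|v|\ge L$ contributes $O(1/L)$, uniformly in $k$. The same is true of the Fresnel integral with phase $\frac12\nabla^2\phi(u_0)v\cdot v$. On bounded sets, $\Theta$ differs from this quadratic form by $o(1)$, and the amplitude differs from $g(u_0)$ by $o(1)$, uniformly in $u_0$. Letting $|t|\to\infty$ and then $L\to\infty$, we find that the integral over $v$ equals
$$g(u_0)\,|\det\nabla^2\phi(u_0)|^{-1/2}\,e\big(-\sgn(t\nabla^2\phi(u_0))/8\big)+o(1).$$
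This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{PrPhase}]
Split the integral in \eqref{Green}. The part outside $\Sigma_1\cup\dots\cup\Sigma_J$ is bounded by Lemma \ref{LmShell}. On $S_j$ the area element is $w\,du$, where $w=\sqrt{1+|\nabla\phi_j|^2}$. So the part over $\Sigma_j$ is
$$\frac i{2\pi}\sum_{a=1}^d\frac{k_a}{|k|}\,\cJ_{\one_{\Sigma_j}\nu_aw}(k).$$
Flat pieces contribute nothing, by Lemma \ref{LmStat}(b). On curved pieces we replace $\one_{\Sigma_j}$ by $g_j$ using (a), and then apply (c). At the stationary point $w=|k|/|t|$ and $|\cK|=|\det\nabla^2\phi_j|/w^{d+1}$. Hence the main term is $u_j(k)e(-h_j(k))$.
\end{proof}

\section{Passage to the space of lattices.}\label{ScLat}

Regard $\alpha$ as a column and put
$$E_N(\alpha)=\begin{pmatrix}\rho^{-1}I_d&N\alpha\\0&N\end{pmatrix}\in SL_{d+1}(\R).$$
Then $(k,l)E_N(\alpha)=(k/\rho,N(k\cdot\alpha+l))$, so $Y_N$ is a sum over the points of the lattice $\Z^{d+1}E_N(\alpha)$. We write $E=(X|\bz)$ for $E\in SL_{d+1}(\R)$ and $\gamma=(K|\bl)$ for $\gamma\in\Gamma$, where $X,K\in\V$ and $\bz,\bl$ are columns. Thus
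$$\gamma E_N(\alpha)=\big(K/\rho\,\big|\,N(K\alpha+\bl)\big).$$
The next proposition is the main step of the proof.

\begin{proposition}\label{PrEqui}
Let $\Psi\in C_c(SL_{d+1}(\R))$. Let $\Phi$ be a real $C^1$ function, positively homogeneous of degree one, on an open cone in $\V$ that contains $X$ for every $(X|\bz)\in\supp\Psi$. Then for every absolutely continuous $\bP$,
$$\lim_{N\to\infty}\int_{\T^d}\sum_{\gamma=(K|\bl)\in\Gamma}\Psi(\gamma E_N(\alpha))\,e(\Phi(K))\,d\bP(\alpha)=\int\Psi(E)\,\kappa(\nabla\Phi(X))\,d\mu(E).$$
\end{proposition}

We begin with some facts about integer matrices. Let $\ell=d(d+1)$ be the dimension of $\V$. An integer matrix $K\in\V$ can be completed to an element of $\Gamma$ if and only if it is \emph{primitive}, that is, of rank $d$ modulo every prime. Equivalently, its rows generate $\Z^d$.

Let $\pi$ be the indicator of the primitive matrices. Let $\pi_P$ be the indicator of the matrices that have rank $d$ modulo every prime $p\le P$. The function $\pi_P$ is periodic, with mean
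$$\fd_P=\prod_{p\le P}\prod_{n=2}^{d+1}(1-p^{-n})\longrightarrow\fd=\frac1{\zeta(2)\cdots\zeta(d+1)}\qquad(P\to\infty).$$
Ekedahl's sieve \cite{Ek,Po} states that, for two coprime integer polynomials, the upper density of the points at which their values share a prime factor greater than $P$ tends to zero as $P\to\infty$. We apply it to two maximal minors of $K$ and obtain
\begin{equation}\label{Sieve}
\lim_{P\to\infty}\limsup_{R\to\infty}R^{-\ell}\sum_{|K|\le R}\big(\pi_P(K)-\pi(K)\big)=0 .
\end{equation}
Expanding $\pi_P$ in its finite Fourier series, we see that for each $\theta\in\V$ the limit
\begin{equation}\label{Mean}
\kappa_P(\theta)=\lim_{L\to\infty}L^{-\ell}\sum_{\Delta\in\{1,\dots,L\}^\ell}\pi_P(K+\Delta)\,e(\langle K+\Delta,\theta\rangle)
\end{equation}
exists uniformly in $K$ and does not depend on $K$. It vanishes if $\theta$ is irrational. If $q\theta$ is integral and $P\ge q$, it equals $\fd_P\kappa(\theta)$ by the Chinese remainder theorem. Hence
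\begin{equation}\label{KappaP}
\lim_{P\to\infty}\kappa_P(\theta)=\fd\,\kappa(\theta)\qquad\text{for all }\theta\in\V .
\end{equation}
Each $\kappa_P$ is positive definite, and therefore so is $\kappa$.

\begin{proof}[Proof of Proposition \ref{PrEqui}]
The sum over $\gamma$ is a periodic function of $\alpha$, bounded uniformly in $N$. Trigonometric polynomials are dense in $L^1$. So it is enough to replace $d\bP$ by $e(\lambda\cdot\alpha)\,d\alpha$, where $\lambda\in\Z^d$, and to show that the resulting integral $I_N(\lambda)$ has the stated limit for $\lambda=0$ and tends to zero otherwise.

Using a partition of unity, we may assume that one maximal minor of $X$ does not vanish on $\supp\Psi$. We take it to be the determinant of the block $B(X)$ formed by the first $d$ rows. The other cases differ only in notation.

\smallskip
\emph{Step 1. Unfolding.} Let $\bz_0(X)$ be the column $(0,\dots,0,1/\det B(X))$. The elements of $SL_{d+1}(\R)$ with a given $X$ are $(X|\bz_0(X)+X\beta)$, where $\beta\in\R^d$. The measure $dX\,d\beta$ is the quotient of Lebesgue measure on square matrices by the differential of the determinant. It is a Haar measure, and by Minkowski's formula (see \cite{Si}) it gives $\Gamma$ the covolume $\zeta(2)\cdots\zeta(d+1)$. Thus $d\mu=\fd\,dX\,d\beta$. Put
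$$\tilde\Psi(X)=\int_{\R^d}\Psi\big(X\,|\,\bz_0(X)+X\beta\big)\,d\beta .$$

Let $K$ be primitive with $\det B(K)\ne0$, and let $\bl$ be one of its completions. All completions form the coset $\bl+K\Z^d$. So summing over them and integrating over $\T^d$ amounts to integrating over $\R^d$ with $\bl$ fixed. Define $\alpha_K$ by requiring the first $d$ entries of $K\alpha_K+\bl$ to vanish. Since $\det(K|\bl)=1$,
\begin{equation}\label{AlphaK}
K\alpha_K+\bl=\bz_0(K).
\end{equation}
Modulo $\Z^d$, the point $\alpha_K$ does not depend on $\bl$. Substitute $\alpha=\alpha_K+\beta/(\rho N)$. Then
$$\gamma E_N(\alpha)=\big(K/\rho\,|\,\bz_0(K/\rho)+(K/\rho)\beta\big),\qquad d\alpha=\rho^{-\ell}d\beta,$$
and $\beta$ is bounded on the support of $\Psi$. Hence
\begin{equation}\label{Unfold}
I_N(\lambda)=\rho^{-\ell}\sum_K\tilde\Psi(K/\rho)\,v_\lambda(K)\,e(\Phi(K))+o(1),
\end{equation}
where $v_\lambda(K)=e(\lambda\cdot\alpha_K)$ for primitive $K$, and $v_\lambda(K)=0$ otherwise.

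\smallskip
\emph{Step 2. Linearization.} Let $K_X$ be the entrywise integer part of $\rho X$, and fix an integer matrix $\Delta$. The gradient $\nabla\Phi$ is continuous and homogeneous of degree zero. So, uniformly for $X\in\supp\tilde\Psi$,
\begin{align*}
\Phi(K_X+\Delta)&=\Phi(\rho X)+\langle K_X+\Delta-\rho X,\nabla\Phi(X)\rangle+o(1)\\
&=\langle K_X+\Delta,\nabla\Phi(X)\rangle+o(1).
\end{align*}
The second equality is Euler's identity. Each integer matrix equals $K_X+\Delta$ on a cube of volume $\rho^{-\ell}$. Therefore, for every bounded function $v$,
\begin{multline}\label{Linear}
\rho^{-\ell}\sum_K\tilde\Psi(K/\rho)\,v(K)\,e(\Phi(K))\\
=\int\tilde\Psi(X)\,v(K_X+\Delta)\,e\big(\langle K_X+\Delta,\nabla\Phi(X)\rangle\big)\,dX+o(1).
\end{multline}

\emph{Step 3. The case $\lambda=0$.} Take $v=\pi_P$ in \eqref{Linear} and average over $\Delta\in\{1,\dots,L\}^\ell$. Let $N\to\infty$ and then $L\to\infty$. By the uniformity in \eqref{Mean} and dominated convergence, the left side of \eqref{Linear} tends to $\int\tilde\Psi\,\kappa_P(\nabla\Phi)\,dX$. Now let $P\to\infty$. Since $v_0=\pi$, it follows from \eqref{Sieve} and \eqref{KappaP} that
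$$I_N(0)\longrightarrow\fd\int\tilde\Psi(X)\,\kappa(\nabla\Phi(X))\,dX=\int\Psi\,\kappa(\nabla\Phi)\,d\mu .$$

\emph{Step 4. The case $\lambda\ne0$.} Let $\Delta_0$ be the matrix whose last row is $(1,0,\dots,0)$ and whose other rows vanish. Take $v=v_\lambda$ in \eqref{Linear}, average over $\Delta=t\Delta_0$ with $1\le t\le L$, and apply the Cauchy--Schwarz inequality. With $\omega(X)=\langle\Delta_0,\nabla\Phi(X)\rangle$ we get
$$|I_N(\lambda)|^2\le C\int|\tilde\Psi(X)|\,\Big|\frac1L\sum_{t=1}^Lv_\lambda(K_X+t\Delta_0)\,e(t\omega(X))\Big|^2dX+o(1).$$
Expand the square. The diagonal terms give $O(1/L)$. Each of the other terms tends to zero by Lemma \ref{LmKloos} below, applied to the weight $|\tilde\Psi|\,e((t-t')\omega)$. Letting $L\to\infty$ completes the proof.
\end{proof}

\begin{lemma}\label{LmKloos}
Let $\lambda\in\Z^d$ and $t\in\Z$ be non-zero. Let $w$ be a continuous function with compact support in $\{X:\det B(X)\ne0\}$. Then
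$$\lim_{N\to\infty}\rho^{-\ell}\sum_Kw(K/\rho)\,v_\lambda(K+t\Delta_0)\,\overline{v_\lambda(K)}=0 .$$
\end{lemma}

\begin{proof}
We may assume that $w$ is smooth. Fix the upper block $B$ of $K$, let $q=|\det B|$, and let $r\in\Z^d$ be the last row. The matrix $K$ is primitive if and only if $r$ generates the group $\Z^d/\Z^dB$. So only those $B$ for which this group is cyclic contribute. Identify the group with $\Z/q\Z$, and write $[r]$ for the class of $r$.

By \eqref{AlphaK}, $B\alpha_K\in\Z^d$ and $r\cdot\alpha_K\equiv1/\det B$ modulo one. Thus $r'\mapsto r'\cdot\alpha_K$ is a homomorphism from $\Z^d/\Z^dB$ to $\T$, and
$$\lambda\cdot\alpha_K\equiv\frac{[\lambda]\,[r]^{-1}}{\det B}\pmod 1 .$$
Put $s=[(t,0,\dots,0)]$. Then $v_\lambda(K+t\Delta_0)\overline{v_\lambda(K)}=\Theta([r])$, where
$$\Theta(y)=e\Big(\frac{[\lambda]\,\big((y+s)^{-1}-y^{-1}\big)}{\det B}\Big)$$
if $y$ and $y+s$ are invertible modulo $q$, and $\Theta(y)=0$ otherwise.

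Write $\Theta([r])=\sum_\eta\widehat\Theta(\eta)e(r\cdot\eta)$, with $\eta\in B^{-1}\Z^d/\Z^d$. Let $\widehat w_B$ be the Fourier transform of $w(B/\rho,\cdot)$. Poisson summation gives
$$\sum_rw(B/\rho,r/\rho)\,\Theta([r])=\rho^d\sum_{\eta\in B^{-1}\Z^d}\widehat\Theta(\eta)\,\widehat w_B(-\rho\eta).$$
The points $\rho\eta$ form the lattice $(B/\rho)^{-1}\Z^d$, and $B/\rho$ stays in a compact set of invertible matrices. So the last sum is at most $C\rho^d\max|\widehat\Theta|$ in absolute value. Trivially, $|\widehat\Theta|\le1$.

Call a prime $p$ \emph{good} for $B$ if $p$ divides $q$ exactly once, and neither $\lambda$ nor $(t,0,\dots,0)$ lies in the row space of $B$ modulo $p$. In that case $[\lambda]$ and $s$ are non-zero modulo $p$. By the Chinese remainder theorem, each $\widehat\Theta(\eta)$ is the product of a number of modulus at most one and a sum
$$\frac1p\sum_{y\bmod p,\ y\ne0,-s}e\Big(\frac{c\,\big((y+s)^{-1}-y^{-1}\big)+c'y}p\Big),\qquad p\nmid cs .$$
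The rational function here has simple poles at $0$ and $-s$. So Weil's bound (see \cite{MM}) shows that this expression is $O(p^{-1/2})$, with an absolute constant.

Whether $p$ is good depends only on $B$ modulo $p^2$. A proportion $p^{-1}+O(p^{-2})$ of matrices has rank $d-1$ modulo $p$. For these, the row space is a uniformly distributed hyperplane, so it contains a given non-zero vector with probability less than $1/p$. Also, $p^2$ divides the determinant for a proportion $1/p$ of the lifts modulo $p^2$. Hence a large prime $p$ is good for a proportion $p^{-1}+O(p^{-2})$ of matrices.

These conditions are independent for different primes, and $\sum1/p$ diverges. So, given $P$, there is $P'$ such that the matrices with no good prime in $[P,P']$ form a periodic set of density less than $1/P$. Summing over $B$, we see that the upper limit of the absolute value of the expression in the lemma is $O(P^{-1/2})$. Since $P$ is arbitrary, the lemma follows.
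\end{proof}

\section{Contribution of the resonant frequencies.}\label{ScRes}

Let $F$ and $b'$ be given by \eqref{DefF} and \eqref{Defb'}. Note that $\xi_m=mX$. Define the finite sum
$$\cY(E,\chi)=\sum_{m\ne0}\sum_{j\le J}F(mE)\,u_j(mX)\,\overline{\chi\big(m\otimes y_j(mX)\big)} .$$
For $\gamma\in\Gamma$, the map $K\mapsto\gamma K$ permutes the matrices in the definition of $\kappa$. Therefore
\begin{equation}\label{Inv}
\kappa(\gamma^T\theta)=\kappa(\theta),\qquad\text{while}\qquad(m\gamma)\otimes y=\gamma^T(m\otimes y).
\end{equation}
So the distribution of $\cY(E,\cdot)$ depends only on $\Gamma E$. We regard $\cY$ as a random variable in the same way as $\cX$.

\begin{proposition}\label{PrFinite}
For every absolutely continuous $\bP$, the sum $Y_N(F,b')$ converges in law to $\cY$.
\end{proposition}

\begin{proof}
Let $f$ be a bounded continuous function on $\mathbb C$, and let $\eps>0$. Choose a non-negative $\Psi_0\in C_c(SL_{d+1}(\R))$ with $\sum_\gamma\Psi_0(\gamma E)\le1$ for all $E$ and $\int\Psi_0\,d\mu>1-\eps$. By Proposition \ref{PrEqui} with $\Phi=0$, the $\bP$-mean of $1-\sum_\gamma\Psi_0(\gamma E_N(\alpha))$ is less than $\eps$ for large $N$. Thus it is enough to show that
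\begin{equation}\label{Test}
\int\sum_\gamma\Psi_0(\gamma E_N(\alpha))\,f\big(Y_N(F,b')\big)\,d\bP\longrightarrow\int\Psi_0(E)\,\bE_\chi f\big(\cY(E,\chi)\big)\,d\mu(E).
\end{equation}

Suppose that $\gamma=(K|\bl)$ and $E=\gamma E_N(\alpha)\in\supp\Psi_0$. Writing $(k,l)=m\gamma$, we have $k=mK=\rho\,mX$, and so
$$Y_N(F,b')=\sum_m\sum_{j\le J}F(mE)\,u_j(mX)\,e(-h_j(mK)).$$
Here $m$ runs over a finite set that depends only on $F$ and $\Psi_0$. Hence $Y_N$ and $\cY$ are uniformly bounded in \eqref{Test}. By the Weierstrass theorem we may assume that $f(Y)$ is a monomial in $Y$ and $\overline Y$.

Then $\Psi_0f(Y_N)$ is a finite sum of terms $\Psi(E)e(\Phi(K))$. In each of them $\Phi(K)$ is a sum of functions $\pm h_j(mK)$, and $mX\in\cC_j$ on $\supp\Psi$ for every pair $(m,j)$ involved. By \eqref{Gradh}, $\nabla\Phi(X)$ is the corresponding sum of the matrices $\pm m\otimes y_j(mX)$. So the corresponding term of $\Psi_0f(\cY)$ is $\Psi(E)\chi(\nabla\Phi(X))$, whose mean over $\chi$ is $\Psi(E)\kappa(\nabla\Phi(X))$. Now \eqref{Test} follows from Proposition \ref{PrEqui}.
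\end{proof}

Each $\Sigma_j$ is compact. So we can let $g_j$ run through a sequence of continuous functions with values in $[0,1]$, supported in a fixed compact subset of $S_j$, that converges to $\one_{\Sigma_j}$ pointwise. The next lemma is proved in Section \ref{ScSeries}.

\begin{lemma}\label{LmApprox}
Let first $g_j\to\one_{\Sigma_j}$ for $j\le J$, and then $\min(T,H,H',J)\to\infty$. Then $\cY\to\cX$ in probability.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThMain}(a)]
Fix $\eps>0$. Choose $T$, $H$, $H'$ and $J$ large, in this order, and then choose $g_j$ close to $\one_{\Sigma_j}$. By Propositions \ref{PrCut} and \ref{PrPhase}, together with \eqref{L1}, we can make
$$\limsup_{N\to\infty}\|\Delta_N-Y_N(F,b')\|_1$$
as small as we like. Since $\bP$ is absolutely continuous, we can therefore ensure that $\bP(|\Delta_N-Y_N(F,b')|>\eps)<\eps$ for all large $N$. By Lemma \ref{LmApprox} we can ensure at the same time that $|\cY-\cX|\le\eps$ with probability at least $1-\eps$. Proposition \ref{PrFinite} now shows that $\Delta_N$ converges in law to $\cX$.
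\end{proof}

\begin{remark}
Condition (A3) enters only through Lemmas \ref{LmSeries} and \ref{LmApprox}. Without it, the argument above shows that the laws of $\Delta_N$ form a Cauchy sequence in the Prokhorov metric. So a limit law, independent of $\bP$, exists under (A1) and (A2) alone. In particular it exists for every bounded domain with $C^2$ boundary.
\end{remark}

\section{Analytic bodies and random tori.}\label{ScApp}

Let $\cZ$ be a set of representatives of the primitive vectors of $\Z^{d+1}$ modulo sign.

\begin{proof}[Proof of Theorem \ref{ThAnalytic}]
Let $y^\pm(\xi)$ be the boundary point of $r\Omega-x$ with outer normal $\pm\xi/|\xi|$. These maps are analytic on $\R^d\setminus\{0\}$, and $y^-(\xi)=y^+(-\xi)$. The series \eqref{DefX} involves only integer powers of the variables $\chi(m\otimes y^\pm(mX))$, $m\in\cZ$. We determine their joint law for almost every $X$.

Consider a finite sum
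$$\theta(X)=\sum_{m\in\cZ}m\otimes f_m(mX),$$
where each $f_m:\R^d\setminus\{0\}\to\R^d$ is bounded and analytic. We claim that if $\theta(X)$ is rational on a set of positive measure, then every $f_m$ is constant. The argument is the classical one from the Darmois--Skitovich theorem.

The function $\theta$ is constant on a set of positive measure. Its domain is the complement of finitely many subspaces of codimension $d\ge2$, so it is connected, and $\theta$ is constant everywhere. Fix $m$ and $u\in\R^d$. For each other $m'$ in the sum choose $v\in\R^{d+1}$ with $m\cdot v=1$ and $m'\cdot v=0$. Differentiation in the direction $v\otimes u$ kills the term $m'$ and acts on $f_m$ as $\partial_u$. Apply all these derivatives, and one more with $m\cdot v=1$. We get $\partial_u^nf_m=0$, where $n$ is the number of terms. As $u$ is arbitrary, $f_m$ is a polynomial. Being bounded, it is constant. This proves the claim.

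Suppose that $n^+y^++n^-y^-$ is constant for some integers $n^\pm$. Replacing $\xi$ by $-\xi$ and subtracting, we find $n^+=n^-$. So either $n^\pm=0$ or the body is centrally symmetric. In the non-symmetric case it follows that, for almost every $X$, no non-trivial integer combination of the matrices $m\otimes y^\pm(mX)$, $m\in\cZ$, is rational. Hence the variables $\chi(m\otimes y^\pm(mX))$ are independent and uniform.

Now let the body be symmetric about $o\notin\Q^d$. Then
$$\chi(m\otimes y^\pm(mX))=\chi(m\otimes o)\,\chi\big(m\otimes(y^+(mX)-o)\big)^{\pm1}.$$
Let $\be_1,\dots,\be_{d+1}$ be the standard basis of $\Z^{d+1}$. Suppose that an integer combination of the matrices $m\otimes(y^+(mX)-o)$, $m\in\cZ$, and $\be_a\otimes o$ is rational on a set of positive measure. By the claim, the coefficients of the first family vanish. Those of the second family then vanish because $o\notin\Q^d$. So for almost every $X$ the values of $\chi$ on these matrices are independent and uniform.

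In both cases the joint law of the phases does not depend on $(r,x)$. The amplitudes \eqref{Defa} for $r\Omega-x$ are $r^{(d-1)/2}$ times those for $\Omega$. So the law of $r^{-(d-1)/2}\cX(r\Omega-x)$ is the same for all pairs $(r,x)$ allowed in the theorem. These pairs have full measure. Integrating Theorem \ref{ThMain}(a) over $(r,x)$ shows that this common law is the limit in \eqref{DFthm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThSemi}]
For almost every $(A,x)$ the conditional distribution of $\alpha$ is absolutely continuous, and $A^{-1}\Omega$ is a curved semialgebraic set. By Theorem \ref{ThMain}(a) and dominated convergence, the normalized error converges in law to the mixture of the laws of $\cX(A^{-1}\Omega-x)$.

If $\Sigma(\xi)$ is finite, its points are distinct modulo $A\Z^d$ for almost every $A$. By Fubini's theorem, the set $A^{-1}\Omega$ satisfies the condition of Theorem \ref{ThMain}(b) for almost every $A$. So almost every law in the mixture is non-degenerate, and hence so is the mixture.
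\end{proof}

\section{The series $\cX$.}\label{ScSeries}

\begin{proof}[Proof of Lemmas \ref{LmSeries} and \ref{LmApprox}]
Put
$$\mathcal A(\xi)=\sum_{y\in\Sigma(\xi)}|a(y,\xi)|,\qquad\mathcal M(\xi,z)=\frac{\mathcal A(\xi)}{|\xi|^{(d+1)/2}}\min(1,|z|^{-1}).$$
The Jacobian of the Gauss map is $|\cK|$. So (A3) and the area formula give
$$\int_{S^{d-1}}\mathcal A^2\le C\int_{S^{d-1}}\sum_{y\in\Sigma(\omega)}\frac{d\omega}{|\cK(y)|}\le C\sigma(\Sigma).$$
Integrating first over $|\xi|$, we obtain
$$\int_{\R^{d+1}}\min(1,\mathcal M^2)=C\int_{S^{d-1}}\mathcal A^{\frac{2d}{d+1}}\;\int_\R\min(1,|z|^{-1})^{\frac{2d}{d+1}}dz<\infty,$$
because $1<2d/(d+1)<2$. Siegel's formula \cite{Si} says that the mean of $\sum_{m\ne0}f(mE)$ over the space of lattices is $\int f$. Hence, for almost every $E$,
\begin{equation}\label{SumM}
\sum_{m\ne0}\mathcal M(mE)^2<\infty .
\end{equation}

A point of a curved piece has only one normal line, and $\Q^d$ is countable. So for almost every $E$ none of the sets $\Sigma(\xi_m)$ contains a rational point. Fix such an $E$ satisfying \eqref{SumM}.

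If $m$ and $m'$ are not parallel, then $m\otimes y-m'\otimes y'$ is rational only when $y$ and $y'$ are rational. Therefore the terms of \eqref{DefX} that belong to different lines $\Z m$, $m\in\cZ$, are orthogonal with respect to $\chi$. For finitely supported coefficients $t(m,y)$ this gives
\begin{equation}\label{Orth}
\bE_\chi\Big|\sum_{m\ne0}\sum_{y\in\Sigma(\xi_m)}t(m,y)\,\overline{\chi(m\otimes y)}\Big|^2\le\sum_{m\in\cZ}\Big(\sum_{n\ne0}\sum_{y\in\Sigma(\xi_m)}|t(nm,y)|\Big)^2 .
\end{equation}
Suppose that
\begin{equation}\label{Dom}
|t(m,y)|\le C\,|a(y,\xi_m)|\,|\xi_m|^{-(d+1)/2}\min(1,|z_m|^{-1}).
\end{equation}
Since $\sum n^{-(d+1)/2}<\infty$, the expression in parentheses in \eqref{Orth} is at most $C\mathcal M(mE)$. By \eqref{SumM} and dominated convergence, every series with coefficients satisfying \eqref{Dom} converges unconditionally in $L^2$. Moreover, its sum is continuous under pointwise convergence of the coefficients, provided that the constant in \eqref{Dom} is fixed. Together with \eqref{Inv}, this proves Lemma \ref{LmSeries}.

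For Lemma \ref{LmApprox}, recall that $\cY$ is a finite sum. As $g_j\to\one_{\Sigma_j}$, it converges to the series with coefficients
$$t(m,y)=F(mE)\,a(y,\xi_m)\,\one_{\Sigma_1\cup\dots\cup\Sigma_J}(y).$$
These satisfy \eqref{Dom} with an absolute constant, because $W$ has total variation $2$. As $T,H,H',J\to\infty$ they converge to the coefficients of \eqref{DefX}. Thus the convergence holds in $L^2$ for almost every $E$, and hence in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}(b)]
By the area formula, the set of $\xi$ with $\Sigma(\xi)\ne\emptyset$ has positive measure if and only if $\Omega$ is curved. This gives the first statement.

Now let $\Omega$ be curved, and suppose that $\cX$ is almost surely constant. For almost every $E$ each term of \eqref{DefX} has zero mean over $\chi$, so the constant is zero. By orthogonality, the sum over the line $\Z\be_1$ vanishes almost surely for almost every $E\in SL_{d+1}(\R)$. That sum depends on $E$ only through its first row $(\xi,z)$. It equals
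$$\frac1{2\pi iz}\sum_{n\ne0}\big(e(nz)-1\big)\lambda_n,\qquad\lambda_n=\frac1{n\,|n\xi|^{(d+1)/2}}\sum_{y\in\Sigma(\xi)}a(y,n\xi)\,\overline{\chi(\be_1\otimes y)}^{\,n}.$$
The coefficients $\lambda_n$ are absolutely summable and do not depend on $z$.

We can choose $\xi$ so that this sum vanishes almost surely for almost every $z$, and so that $\Sigma(\xi)$ is finite and non-empty, with points distinct modulo $\Z^d$. By Fubini's theorem and the uniqueness of Fourier series, $\lambda_1=0$ almost surely. That is,
$$\bE_\chi\Big|\sum_{y\in\Sigma(\xi)}a(y,\xi)\,\overline{\chi(\be_1\otimes y)}\Big|^2=0 .$$
Points in different classes modulo $\Q^d$ give orthogonal terms, so the same identity holds for each class. Take one class, a point $y_0$ in it, and a common denominator $q$ of the differences $y-y_0$. By the definition of $\kappa$,
$$\sum_{y}a(y,\xi)\,e\big(-k\cdot(y-y_0)\big)=0$$
whenever $k$ is the first row of a matrix $K$ that has rank $d$ modulo each prime factor of $q$. Here the sum is over the chosen class. Every $k\in(\Z/q\Z)^d$ is such a row, since the other rows may form the identity matrix. But the characters $k\mapsto e(-k\cdot(y-y_0))$ are distinct, hence linearly independent, and $a(y,\xi)\ne0$. This contradiction completes the proof.
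\end{proof}

\end{document}
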